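\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{question*}{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\acts}{\curvearrowright}

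\begin{document}

\title[Amenable subalgebras and recurrent measures]{Amenable von Neumann subalgebras, recurrent measures and hyperfinite equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a subgroup of an exact countable group $\Gamma$. We give necessary and sufficient conditions for $Q\rtimes\Lambda$ to be maximal amenable in $Q\rtimes\Gamma$ for all trace preserving actions on amenable algebras, and for it to absorb the amenable subalgebras that meet it diffusely. The first condition is the singularity of Boutonnet and Carderi, whose theorem therefore has a converse. The second is obtained by replacing invariant measures with recurrent ones. Both properties are already decided by hyperfinite equivalence relations, which we build from measures on a compact $\Gamma$-space by means of a Poisson point process.
\end{abstract}

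\maketitle

\section*{Introduction}

A tracial von Neumann algebra $A$ is \emph{amenable} when its trace extends to an $A$-central state on $B(L^2A)$. Since Connes' theorem \cite{Co76}, such algebras are understood up to isomorphism. It is much harder to understand how they sit inside a given non-amenable algebra. The first result of this kind is due to Popa \cite{Po83}: a free generator of $F_n$ generates a maximal amenable subalgebra of $LF_n$.

Boutonnet and Carderi \cite{BC15} found a dynamical explanation for such examples. They introduced \emph{singular} subgroups $\Lambda<\Gamma$, and showed that for these $Q\rtimes\Lambda$ is maximal amenable in $Q\rtimes\Gamma$ whenever $Q$ is amenable. Their criterion applies to hyperbolic groups, to amalgams and to lattices of higher rank.

Popa's example has a stronger property, called \emph{amenable absorption}: it contains every amenable subalgebra that meets it in a diffuse algebra. Absorption was established for free products by Houdayer \cite{Ho15} and Ozawa \cite{Oz15}, and for amalgamated free products by Boutonnet and Houdayer \cite{BH18}. For infinite maximal amenable subgroups of hyperbolic groups it was announced in \cite[Section 2.1]{BC15}. It was proved recently by Ariza Mejia, Chifan, Fernandez Quero and Ioana \cite{ACFI26}, along with results on acylindrically hyperbolic groups. In a free group factor every diffuse maximal amenable subalgebra is absorbing. This was conjectured by Peterson and Thom \cite{PT11} and follows from \cite{Ha22,BeC22,BoC23}.

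These results give sufficient conditions, and those on absorption are each tied to a particular geometry.

\begin{question*}
Exactly which subgroups give rise to maximal amenable subalgebras, and which to absorbing ones?
\end{question*}

We answer both parts for exact groups, in the form in which the criterion of \cite{BC15} is stated, namely for all trace preserving actions at once.

\begin{defn*}
Let $\Gamma$ act continuously on a compact space $X$ and let $\Lambda<\Gamma$. A Borel set $E\subset X$ is \emph{$\Lambda$-transient} if $\sup_{x\in X}|\{s\in\Lambda : sx\in E\}|<\infty$. A measure is \emph{$\Lambda$-recurrent} if it vanishes on all $\Lambda$-transient sets. With respect to $X$, the subgroup $\Lambda$ is
\begin{itemize}
\item \emph{singular} \cite{BC15} if it is amenable and $g\mu\perp\mu$ for all $\Lambda$-invariant $\mu\in\Prob(X)$ and all $g\notin\Lambda$;
\item \emph{recurrently singular} if $g\mu\perp\mu$ for all $\Lambda$-recurrent $\mu\in\Prob(X)$ and all $g\notin\Lambda$.
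\end{itemize}
\end{defn*}

A countable group is exact if and only if it has an amenable action on a compact metrizable space. One can take the Gromov boundary for a hyperbolic group, and the flag manifold for a discrete subgroup of $\SL_n(\R)$. Any one such action decides both questions.

\begin{letterthm}\label{thmA}
Let $\Gamma\acts X$ be an amenable action of a countable group on a compact metrizable space. For an amenable subgroup $\Lambda<\Gamma$, the following are equivalent.
\begin{enumerate}
\item $\Lambda$ is singular with respect to $X$.
\item $Q\rtimes\Lambda$ is maximal amenable in $Q\rtimes\Gamma$, for every trace preserving action on an amenable algebra $(Q,\tau)$.
\item $\cR_\Lambda$ is maximal hyperfinite in $\cR_\Gamma$, for every free ergodic probability measure preserving (pmp) action of $\Gamma$.
\end{enumerate}
\end{letterthm}

The implication $(1)\Rightarrow(2)$ is the main theorem of \cite{BC15}. What is new is the converse. It shows that Ozawa's reformulations of singularity, recorded in \cite{BC15}, are necessary conditions as well. One of them is a version of Popa's asymptotic orthogonality property.

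\begin{letterthm}\label{thmB}
Let $\Gamma\acts X$ be as in Theorem \ref{thmA}. For any subgroup $\Lambda<\Gamma$, the following are equivalent.
\begin{enumerate}
\item $\Lambda$ is recurrently singular with respect to $X$.
\item Let $\Gamma\acts(Q,\tau)$ be any trace preserving action, and let $A\subset Q\rtimes\Gamma$ be amenable relative to $Q$. If $A\cap(Q\rtimes\Lambda)$ is diffuse relative to $Q$, then $A\subset Q\rtimes\Lambda$.
\item For every free ergodic pmp action of $\Gamma$, every hyperfinite $\cS\subset\cR_\Gamma$ such that $\cS\cap\cR_\Lambda$ is aperiodic is contained in $\cR_\Lambda$.
\end{enumerate}
The implication $(1)\Rightarrow(2)$ holds for every countable group and every compact $\Gamma$-space.
\end{letterthm}

For $Q=\C$, condition (2) says that $L\Lambda$ contains every amenable subalgebra of $L\Gamma$ that it meets diffusely. If $\Lambda$ is amenable, then $L\Lambda$ is the only maximal amenable extension of each of its diffuse subalgebras.

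\begin{lettercor}\label{corC}
Condition $(2)$ of Theorem \ref{thmB} holds in each of the following cases.
\begin{enumerate}
\item $\Lambda$ is hyperbolically embedded in $\Gamma$.
\item $\Gamma=\SL_n(\Z)$ and $\Lambda$ is the stabilizer of the set of eigenlines of a totally real number field of degree $n\ge2$ without intermediate subfields.
\item $\Gamma$ is measure equivalent to a hyperbolic group and $\Lambda$ is an infinite maximal amenable subgroup.
\end{enumerate}
\end{lettercor}

The first case overlaps with \cite{ACFI26,Ho15,Oz15}, and we include it because the proof is now short. The second produces a diffuse abelian absorbing subalgebra of $L(\SL_n(\Z))$ for every $n\geq3$. The third uses Theorem \ref{thmB} in the direction $(3)\Rightarrow(2)$, which turns a theorem about equivalence relations into one about arbitrary amenable subalgebras.

That direction rests on a general fact. As far as its position relative to subgroups is concerned, an amenable subalgebra can always be replaced by a hyperfinite equivalence relation.

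\begin{letterthm}\label{thmD}
Let $\Gamma$ be a countable exact group acting on $(Q,\tau)$, and let $A\subset Q\rtimes\Gamma$ be amenable relative to $Q$. There exist a free pmp action $\Gamma\acts(\Omega,\bP)$ and a hyperfinite subrelation $\cS\subset\cR_\Gamma$ with the following properties, where $p(g):=\bP\{\omega:(g\omega,\omega)\in\cS\}$.
\begin{enumerate}[(i)]
\item If $v_g\in A$, then $p(g)=1$.
\item $\|E_Q(uv_g^*)\|_1\le 2\,p(g)^{1/2}$ for all $u\in\cU(A)$ and $g\in\Gamma$.
\item If $\Lambda<\Gamma$ and $A\cap(Q\rtimes\Lambda)$ is diffuse relative to $Q$, then $\cS\cap\cR_\Lambda$ is aperiodic.
\end{enumerate}
\end{letterthm}

The proofs go in two steps. As in \cite{BC15}, a central state for $A$ gives a measure $\mu$ on $X$, and we observe that diffuse subalgebras force $\mu$ to be recurrent. We then let every $g\in\Gamma$ draw a sample from $g\mu$, using one invariant source of randomness, and we declare two elements equivalent when they draw the same sample. This is the correlated sampling of Kleinberg and Tardos \cite{KT02}, in the Poisson form used in \cite{LE18,AS19}. We make it equivariant by running it on the Maharam extension \cite{Ma64}. Poisson processes on infinite measure preserving boundary actions appear in a different context in \cite{FMW23}.

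The results have three limits. The converse implications use exactness, and we do not know whether they hold without it. They also need the crossed products: Proposition \ref{amalgam} gives a non-singular subgroup for which $L\Lambda$ is maximal amenable. Finally, we do not prove the Peterson--Thom property for hyperbolic groups, since it involves subalgebras unrelated to any subgroup.

\section*{Notations and conventions}

Groups are countable and subalgebras are unital. Given a trace preserving action $\Gamma\acts(Q,\tau)$, we put $M=Q\rtimes\Gamma$, and we write $v_g$ for the canonical unitaries and $E_Q$ for the trace preserving conditional expectation. The basic construction $\langle M,e_Q\rangle$ contains a copy of $\ell^\infty(\Gamma)$ that commutes with $Q$, and on which the $v_g$ implement left translation.

A subalgebra $A\subset M$ is \emph{amenable relative to $Q$} if $\tau$ extends to an $A$-central state on $\langle M,e_Q\rangle$ \cite{OP10}. This holds whenever $A$ is amenable. We call $D\subset M$ \emph{diffuse relative to $Q$} if it contains unitaries $u_n$ with $\|E_Q(u_nv_g^*)\|_2\to0$ for all $g\in\Gamma$. For $Q=\C$ this means that $D$ is diffuse.

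Measures on compact spaces are Radon, and $(g\mu)(E)=\mu(g^{-1}E)$. For probability measures, the mass of the infimum is $\|\mu\wedge\mu'\|=\min_E\big(\mu(E)+\mu'(E^c)\big)$. It vanishes exactly when $\mu\perp\mu'$. An action on a compact space $X$ is \emph{amenable} if there are continuous maps $\theta_n:X\to\Prob(\Gamma)$ with $\sup_x\|\theta_n(gx)-g\theta_n(x)\|_1\to0$ for all $g$. For the link with exactness, see \cite[Section 5.1]{BO08}.

For a free pmp action of $\Gamma$, the orbit relation of a subgroup $\Lambda$ is denoted $\cR_\Lambda$. A relation is \emph{aperiodic} if almost all its classes are infinite. By Connes, Feldman and Weiss, a pmp relation $\cS$ is hyperfinite as soon as there are Borel assignments $\omega\mapsto\eta_n^\omega\in\Prob([\omega]_\cS)$ with $\|\eta_n^\omega-\eta_n^{\omega'}\|_1\to0$ for almost every $\omega$ and all $\omega'\in[\omega]_\cS$. For this and other standard facts on hyperfiniteness we refer to \cite{CFW81,KM04}.

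\section{Recurrently singular subgroups}

In this section we prove Theorems \ref{thmA} and \ref{thmB}. We use the notions of transience and recurrence for arbitrary Borel actions.

\begin{rem}
Finite unions and $\Lambda$-translates of $\Lambda$-transient sets are $\Lambda$-transient. A measure dominated by a $\Lambda$-recurrent one is $\Lambda$-recurrent. If $E$ is $\Lambda$-transient and $\mu$ is finite, then $\sum_{s\in\Lambda}\mu(sE)<\infty$. So when $\Lambda$ is infinite, invariant probability measures are recurrent. In particular an infinite amenable subgroup that is recurrently singular is singular.
\end{rem}

\subsection{From subalgebras to measures}

\begin{prop}\label{measure}
Let $\Gamma$ act continuously on a compact space $X$, and let $A\subset Q\rtimes\Gamma$ be amenable relative to $Q$. There exists $\mu\in\Prob(X)$ with the following properties.
\begin{enumerate}[(i)]
\item If $v_g\in A$, then $g\mu=\mu$.
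\item $\|E_Q(uv_g^*)\|_1^2\le2\|\mu\wedge g\mu\|$ for all $u\in\cU(A)$ and $g\in\Gamma$.
\item If $\Lambda<\Gamma$ and $A\cap(Q\rtimes\Lambda)$ is diffuse relative to $Q$, then $\mu$ is $\Lambda$-recurrent.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an $A$-central state $\varphi$ on $\langle M,e_Q\rangle$ extending $\tau$. We work in its GNS representation, with cyclic vector $\xi$, so that $\|x\xi\|=\|x\|_2$ for $x\in M$. Choose $x_0\in X$ and represent $C(X)$ through the equivariant map $f\mapsto(f(gx_0))_g\in\ell^\infty(\Gamma)$. The associated spectral projections $P_E$, for Borel sets $E\subset X$, commute with $Q$ and satisfy $v_gP_Ev_g^*=P_{gE}$. Put $\mu(E):=\|P_E\xi\|^2$.

If $u\in\cU(A)$, then $u\xi$ and $\xi$ define the same state. Hence
\begin{equation}\label{eq1}
\|P_Eu\xi\|^2=\mu(E).
\end{equation}
For $b\in Q$ and $g\in\Gamma$ we have $P_Ebv_g\xi=bv_gP_{g^{-1}E}\xi$, and therefore
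\begin{equation}\label{eq2}
\|P_Ebv_g\xi\|^2\le\min\big\{\|b\|_2^2,\ \|b\|_\infty^2\,\mu(g^{-1}E)\big\}.
\end{equation}

(i) Apply \eqref{eq1} to $u=v_g$.

(ii) Choose $E$ with $\mu(E)+(g\mu)(E^c)=\|\mu\wedge g\mu\|$. For $b$ in the unit ball of $Q$,
\[
|\tau(b^*uv_g^*)|=|\langle u\xi,bv_g\xi\rangle|\le\|P_Eu\xi\|+\|P_{E^c}bv_g\xi\|\le\mu(E)^{1/2}+(g\mu)(E^c)^{1/2}.
\]
The right-hand side is at most $(2\|\mu\wedge g\mu\|)^{1/2}$. Now take the supremum over $b$.

(iii) Let $u_n$ be unitaries in $A\cap(Q\rtimes\Lambda)$ whose Fourier coefficients tend to $0$ in $\|\cdot\|_2$. By Kaplansky's density theorem there are finite sums $x_n=\sum_{s\in\Lambda}b_{n,s}v_s$ with $\|x_n\|_\infty\le1$ and $\|x_n-u_n\|_2\to0$. Then $\|b_{n,s}\|_\infty\le1$, and $\|b_{n,s}\|_2\to0$ for each $s$.

Let $E$ be $\Lambda$-transient and let $F\subset\Lambda$ be a finite set containing $e$. The set $E':=FE$ is transient, say with bound $K$. Since $P_{\Lambda E}$ commutes with $x_n$, we have $P_Ex_n=P_Ex_nP_{\Lambda E}$. With \eqref{eq1} this gives
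\begin{equation}\label{eq3}
\mu(E)^{1/2}\le\|u_n-x_n\|_2+\|P_{E'}x_nP_{E'}\xi\|+\mu(\Lambda E\setminus E')^{1/2}.
\end{equation}
Now $P_{E'}x_nP_{E'}\xi=\sum_sP_{E'\cap sE'}\,b_{n,s}v_s\xi$, and $\sum_sP_{E'\cap sE'}\le K$. The Cauchy--Schwarz inequality and \eqref{eq2} yield
\[
\|P_{E'}x_nP_{E'}\xi\|^2\le K\sum_{s\in\Lambda}\min\big\{\|b_{n,s}\|_2^2,\ \mu(E'\cap s^{-1}E')\big\}.
\]
As $\sum_s\mu(E'\cap s^{-1}E')\le K$, this tends to $0$ by dominated convergence. So \eqref{eq3} shows that $\mu(E)\le\mu(\Lambda E\setminus FE)$. Letting $F$ increase to $\Lambda$, we get $\mu(E)=0$.
\end{proof}

\begin{thm}\label{sufficient}
Let $\Gamma$ be any countable group, and let $\Lambda<\Gamma$ be recurrently singular with respect to some compact $\Gamma$-space. Then condition $(2)$ of Theorem \ref{thmB} holds.
\end{thm}

\begin{proof}
Take $A$ as in that condition and $\mu$ as in Proposition \ref{measure}. By (iii), $\mu$ is $\Lambda$-recurrent, so $g\mu\perp\mu$ for $g\notin\Lambda$. By (ii), the Fourier coefficients of every $u\in\cU(A)$ vanish outside $\Lambda$.
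\end{proof}

Using (i) in place of (iii), the same lines recover the theorem of \cite{BC15}.

\subsection{From measures to equivalence relations}

Let $\Gamma$ act on a compact metrizable space $X$ and fix $\mu\in\Prob(X)$. We first realize $\mu$ as a set of measure one in a measure preserving action.

Let $\nu$ be a convex combination of all the measures $g\mu$ with positive coefficients. It is quasi-invariant. Define $r_g$ by $\nu(gE)=\int_Er_g\,d\nu$. On an invariant conull Borel set $X_0$ we may assume that $0<r_g<\infty$ and $r_{gh}(x)=r_g(hx)r_h(x)$ everywhere. The Maharam extension is the action
\[
g(x,t)=\big(gx,\,t/r_g(x)\big)\quad\text{on}\quad Y:=X_0\times(0,\infty).
\]
It preserves the measure $m:=\nu\otimes\Leb$. Put
\[
W:=\Big\{(x,t)\in Y: t<\frac{d\mu}{d\nu}(x)\Big\}.
\]
The projection of $m|_W$ to $X$ is $\mu$. Up to a null set, $gW$ is the region under the graph of $d(g\mu)/d\nu$. Hence
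\begin{equation}\label{eq4}
m(W)=1\qquad\text{and}\qquad m(W\cap g^{-1}W)=m(gW\cap W)=\|\mu\wedge g\m\|.
\end{equation}

The next lemma is a form of Maharam's theorem \cite{Ma64}. We prove it because we need it for arbitrary groups.

\begin{lem}\label{maharam}
If $\mu$ is $\Lambda$-recurrent, then so is $m|_W$.
\end{lem}

\begin{proof}
Let $D$ be the set of $x\in X_0$ such that $r_s(x)\to0$ as $s\to\infty$ in $\Lambda$. It is $\Lambda$-invariant. We first show that $\mu(D)=0$. Let $D_k$ consist of those $x\in D$ for which $r_s(x)\le1$ for all $s\in\Lambda$, with equality for at most $k$ values of $s$. If $sx$ and $s'x$ lie in $D_k$, then both $r_{s's^{-1}}(sx)$ and its inverse $r_{ss'^{-1}}(s'x)$ are at most $1$, so they equal $1$. Thus $D_k$ is transient. If $x\in D$, then $s\mapsto r_s(x)$ attains its maximum at some $s_0$, and $s_0x$ lies in some $D_k$. So $D$ is a countable union of transient sets, and $\mu(D)=0$.

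Now let $E\subset W$ be transient with bound $K$, and put $Y_a:=X_0\times(0,a)$ for $a\in\N$. Then
\[
\int_E\sum_{s\in\Lambda}1_{Y_a}(sy)\,dm(y)=\sum_{s\in\Lambda}m(sE\cap Y_a)\le Ka.
\]
So for almost every $(x,t)\in E$ and every $a$, only finitely many $s$ satisfy $t/r_s(x)<a$. This means that $x\in D$. Hence $m(E)\le\mu(D)=0$.
\end{proof}

\begin{prop}\label{sampling}
Let $\Gamma\acts X$ be an amenable action on a compact metrizable space and let $\mu\in\Prob(X)$. There exist a free pmp action $\Gamma\acts(\Omega,\bP)$ and a hyperfinite subrelation $\cS\subset\cR_\Gamma$ with the following properties.
\begin{enumerate}[(i)]
\item For all $g\in\Gamma$,
\[
\bP\{\omega:(g\omega,\omega)\in\cS\}=\frac{\|\mu\wedge g\mu\|}{2-\|\mu\wedge g\mu\|}.
\]
\item If $\Lambda<\Gamma$ and $\mu$ is $\Lambda$-recurrent, then $\cS\cap\cR_\Lambda$ is aperiodic.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma$ act on $Y\times(0,\infty)$, trivially on the second coordinate, which we call the \emph{label}. Consider the Poisson point process on this space with intensity $m\otimes\Leb$. Its law is $\Gamma$-invariant. Let $(\Omega,\bP)$ be its product with the Bernoulli shift on $[0,1]^\Gamma$. The second factor only serves to make the action free, and we regard $\omega\in\Omega$ as a countable subset of $Y\times(0,\infty)$.

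If $V\subset Y$ and $0<m(V)<\infty$, then almost surely there is a unique point of $\omega$ over $V$ with smallest label. We call it the \emph{first point over $V$}. Its $Y$-coordinate has law $m|_V/m(V)$. Let $z(\omega)=(y(\omega),\ell(\omega))$ be the first point over $W$, and let $x(\omega)\in X$ be the first coordinate of $y(\omega)$. These maps are defined on an invariant conull set on which the action is free. Put
\[
\cS:=\{(g\omega,\omega): z(g\omega)=g\,z(\omega)\}.
\]
This is an equivalence relation contained in $\cR_\Gamma$.

(i) The point $g^{-1}z(g\omega)$ is the first point of $\omega$ over $g^{-1}W$. It equals $z(\omega)$ exactly when the first point over $W\cup g^{-1}W$ lies over $W\cap g^{-1}W$. This has probability $m(W\cap g^{-1}W)/m(W\cup g^{-1}W)$, and \eqref{eq4} gives the formula.

\smallskip
\noindent\textbf{Claim.} The relation $\cS$ is hyperfinite.

Let $\theta_n:X\to\Prob(\Gamma)$ witness the amenability of the action. Define a probability measure on the orbit $\Gamma\omega$ by
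\[
\zeta_n^\omega:=\sum_{h\in\Gamma}\theta_n(x(\omega))(h)\,\delta_{h^{-1}\omega}.
\]
If $(g\omega,\omega)\in\cS$, then $x(g\omega)=gx(\omega)$. Substituting $h=gk$ in $\zeta_n^{g\omega}$, we find
\[
\|\zeta_n^{g\omega}-\zeta_n^\omega\|_1=\|\theta_n(gx(\omega))-g\theta_n(x(\omega))\|_1\longrightarrow0.
\]
Fix an enumeration of $\Gamma$. Map $\Gamma\omega$ to $[\omega]_\cS$ by sending $\omega'$ to $h\omega'$, where $h$ is the first element with $h\omega'\in[\omega]_\cS$. This map depends only on the class $[\omega]_\cS$. So the images $\eta_n^\omega\in\Prob([\omega]_\cS)$ of the measures $\zeta_n^\omega$ are asymptotically constant along classes, which proves the claim.

\smallskip
(ii) Fix $K\in\N$. Let $Z$ be the set of $\omega$ such that $\ell(\omega)\le K$ and the $(\cS\cap\cR_\Lambda)$-class of $\omega$ has at most $K$ elements. It suffices to show that $\bP(Z)=0$. There is a function $0\le f\le1_W$ on $Y$ such that
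\[
\int_Ef\,dm=\bP\{\omega\in Z: y(\omega)\in E\}\qquad\text{for all Borel sets }E\subset Y.
\]
Since $\bP$ is invariant,
\[
\sum_{s\in\Lambda}\int_{sE}f\,dm=\int_\Omega\big|\{s\in\Lambda: s\omega\in Z,\ s^{-1}y(s\omega)\in E\}\big|\,d\bP(\omega).
\]
Each $s$ counted on the right gives a point $s^{-1}z(s\omega)$ of $\omega$ in $E\times(0,K]$. If $s$ and $s'$ give the same point, then $(s'\omega,s\omega)\in\cS\cap\cR_\Lambda$. So each point arises at most $K$ times. The expected number of points in $E\times(0,K]$ is $Km(E)$, and the sum is therefore at most $K^2m(E)$.

As $E$ is arbitrary, $\sum_{s\in\Lambda}f(sy)\le K^2$ for almost every $y$. For each $\delta>0$, the set $\{f>\delta\}\subset W$ is then transient, after removing a null set. By Lemma \ref{maharam} it is null. Thus $\bP(Z)=\int f\,dm=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The implication $(1)\Rightarrow(2)$ follows from parts (i) and (ii) of Proposition \ref{measure}. For $(2)\Rightarrow(3)$, take $Q=L^\infty(\Omega)$ and recall that the von Neumann algebra $L\cS$ of a hyperfinite relation is amenable.

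Suppose that (1) fails. Choose a $\Lambda$-invariant $\mu$ and $g\notin\Lambda$ with $\mu\wedge g\mu\ne0$, and apply Proposition \ref{sampling}. By (i), the hyperfinite relation $\cS$ contains $\cR_\Lambda$, and it contains $(g\omega,\omega)$ with positive probability. The action is free, so $\cS\neq\cR_\Lambda$. These properties persist on a non-null set of ergodic components of $\bP$. Hence (3) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The implication $(1)\Rightarrow(2)$ is Theorem \ref{sufficient}.

$(2)\Rightarrow(3)$. Take $Q=L^\infty(\Omega)$ and $A=L\cS$. The aperiodic hyperfinite relation $\cS\cap\cR_\Lambda$ is generated by an aperiodic transformation $T$. The corresponding unitary $u\in A\cap(Q\rtimes\Lambda)$ satisfies $\|E_Q(u^nv_g^*)\|_2^2=\bP\{T^n\omega=g\omega\}$. These events are disjoint as $n$ varies, so their probabilities tend to $0$. By (2), $A\subset Q\rtimes\Lambda$, that is, $\cS\subset\cR_\Lambda$.

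$(3)\Rightarrow(1)$. Suppose that $\mu$ is $\Lambda$-recurrent and $\mu\wedge g\mu\ne0$ for some $g\notin\Lambda$. Proposition \ref{sampling} gives a hyperfinite $\cS\not\subset\cR_\Lambda$ with $\cS\cap\cR_\Lambda$ aperiodic. Passing to a suitable ergodic component contradicts (3).
\end{proof}

\section{Examples}

\subsection{Hyperbolically embedded subgroups}

Suppose that $\Lambda$ is hyperbolically embedded in $\Gamma$ with respect to a set $S$, in the sense of \cite{DGO17}. Let $d$ be the distance in the Cayley graph for the alphabet $S\sqcup\Lambda$. The relative metric $\widehat d$ on $\Lambda$ is left invariant and has finite balls. A \emph{component} of a closed path is a maximal subpath labelled by letters of $\Lambda$. It is \emph{isolated} if no other component lies in the same left coset of $\Lambda$. We use two facts from \cite[Section 4]{DGO17}.
\begin{itemize}
\item Adding finitely many elements to $S$ preserves hyperbolic embeddedness.
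\item There is $C>0$ such that the label of an isolated component of a geodesic $n$-gon is at $\widehat d$-distance at most $nC$ from $e$.
\end{itemize}

\begin{prop}\label{hypemb}
A hyperbolically embedded subgroup is recurrently singular with respect to the Stone--\v Cech compactification $\beta\Gamma$.
\end{prop}

\begin{proof}
Fix $g\notin\Lambda$. We may assume that $g\in S$. Let $E_0$ be the set of $x\in\Gamma$ such that $e$ is a point of $\Lambda$ nearest to $x$. Suppose that $x\in sE_0\cap tE_0$ with $s\neq t$ in $\Lambda$. Geodesics from $x$ to $s$ and to $t$ meet $\Lambda$ only at their endpoints. So the edge from $s$ to $t$ is an isolated component of a geodesic triangle, and $\widehat d(s,t)\le3C$. Thus $E_0$ is transient. So is $E:=FE_0$, where $F$ is the $\widehat d$-ball of radius $5C$ around $e$.

We claim that $\Gamma=E\cup gE$. Given $x\in\Gamma$, choose $s,t\in\Lambda$ with $x\in sE_0$ and $x\in gtE_0$. Consider the geodesic pentagon with vertices $x,s,e,g,gt$, whose middle sides are labelled by $s^{-1}\in\Lambda$, $g\in S$ and $t\in\Lambda$. Suppose that $d(x,\Lambda)\le d(x,g\Lambda)$. Then the side $[x,s]$ avoids $g\Lambda$, and $[x,gt]$ meets $g\Lambda$ only at its endpoint. So $[g,gt]$ is trivial or an isolated component. Hence $t\in F$ and $x\in gE$. In the opposite case, the same argument gives $s\in F$ and $x\in E$.

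The closure $\overline E\subset\beta\Gamma$ is transient, because a non-empty finite intersection of its translates is open and so meets $\Gamma$. Moreover $\beta\Gamma=\overline E\cup g\overline E$. If $\mu$ is $\Lambda$-recurrent, it vanishes on $\overline E$ while $g\mu$ vanishes on $g\overline E$. Therefore $g\mu\perp\mu$.
\end{proof}

With Theorem \ref{sufficient}, this proves Corollary \ref{corC}(1). Neither exactness of $\Gamma$ nor amenability of $\Lambda$ is needed.

\subsection{Tori in $\SL_n(\Z)$}

Let $K$ be a totally real number field of degree $n\ge2$ whose only subfields are $\Q$ and $K$. A basis of its ring of integers embeds $K$ in $M_n(\Q)$. This copy of $K$ is diagonalizable over $\R$, with eigenlines $L_1,\dots,L_n$. The absolute Galois group of $\Q$ permutes these lines as it permutes the embeddings of $K$, hence transitively and primitively.

Let $\Lambda$ be the stabilizer of $\{L_1,\dots,L_n\}$ in $\Gamma=\SL_n(\Z)$. The finite index subgroup $\Lambda_0$ fixing each line is the group of units of $K$ of norm one, which has rank $n-1$. The quotient $\Lambda/\Lambda_0$ acts faithfully on $K$ by field automorphisms. So $\Lambda$ is abelian when $K$ has no non-trivial automorphism, for instance when $n\geq3$ and the Galois group is $S_n$. Such totally real fields exist in every degree $n\ge3$.

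\begin{prop}\label{torus}
The subgroup $\Lambda$ is recurrently singular with respect to the projective space $\mathrm P(\R^n)$.
\end{prop}

\begin{proof}
Let $\mu$ be $\Lambda$-recurrent and suppose that $\sigma:=\mu\wedge g\mu\neq0$. We must show that $g\in\Lambda$. The measure $\sigma$ is recurrent for both $\Lambda$ and $g\Lambda g^{-1}$.

The diagonal group acts properly on the complement of the $n$ coordinate hyperplanes, and hence so does $\Lambda$. Compact subsets of this complement are therefore transient, and $\sigma$ is carried by the hyperplanes. Let $V\subset\R^n$ be a subspace of minimal dimension with $\sigma(\mathrm PV)>0$. Then $V\neq\R^n$.

By minimality, the set
\[
E:=\mathrm PV\setminus\bigcup\{\mathrm P(sV): s\in\Lambda,\ sV\ne V\}
\]
has positive $\sigma$-measure. If $sx$ and $s'x$ belong to $E$, then $s's^{-1}V=V$. As $E$ is not transient, the stabilizer of $V$ in $\Lambda$ is infinite. So $V$ is invariant under a unit different from $\pm1$. This unit generates $K$ and has $n$ distinct eigenvalues. It follows that $V$ is spanned by some of the lines $L_i$. In the same way, $V$ is spanned by some of the lines $gL_i$.

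Consider all the subspaces that are spanned both by lines $L_i$ and by lines $gL_i$. This family is stable under intersections and Galois conjugation. Let $V_0\subset V$ be a minimal non-zero member. Its Galois conjugates are equal or have zero intersection, so they form a system of blocks for the action on $\{L_1,\dots,L_n\}$. By primitivity $V_0$ is a line. Thus $L_i=gL_j$ for some $i,j$. Applying the Galois group, we see that $g$ permutes the eigenlines, so $g\in\Lambda$.
\end{proof}

Corollary \ref{corC}(2) now follows from Theorem \ref{sufficient}.

\subsection{An amalgamated free product}

The next example shows that Theorem \ref{thmA} would be false if condition (2) were only required for $Q=\C$.

\begin{prop}\label{amalgam}
Let $\Lambda=\langle s\rangle$ be infinite cyclic. Put $\Sigma=\langle s^2\rangle$, $H=(\Z/2)\wr\Sigma$ and $\Gamma=\Lambda*_\Sigma H$. Then $L\Lambda$ is maximal amenable in $L\Gamma$, but $\Lambda$ is not singular with respect to any compact space.
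\end{prop}

\begin{proof}
Let $\Gamma$ act on $\{0,1\}$, with $s$ exchanging the two points and $H$ fixing them. Take the product with a Bernoulli shift, and let $\Omega_0$ be the half lying over $0$. Consider the relation generated by $\cR_\Lambda$ and the action of $H$ on $\Omega_0$. Each of its classes meets $\Omega_0$ in one $H$-orbit, so it is hyperfinite. It strictly contains $\cR_\Lambda$. By \cite{BC15}, $\Lambda$ is not singular.

Let $T$ be the Bass--Serre tree with its vertices of degree two erased. Its vertex set is $\Gamma/H$ and its edge set is $\Gamma/\Lambda$. The base edge joins $o:=H$ to $so$. Let $X$ be the union of the vertices and the ends of $T$, with the compact topology generated by half-trees, as in \cite[Section 2.2]{BC15}. The group $\Sigma$ permutes freely the other edges at $o$ and at $so$. So a $\Lambda$-invariant probability measure vanishes on the half-trees behind these edges, and it must be $\frac12(\delta_o+\delta_{so})$.

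Let $A\supset L\Lambda$ be amenable, and keep the notation of the proof of Proposition \ref{measure}. By \eqref{eq1}, each vector in $A\xi$ is supported on $\{o,so\}$. For $y\in L\Lambda$, the vectors $y\xi$ and $v_sy\xi=yv_s\xi$ define the same state. Hence
\begin{equation}\label{eq5}
\|P_{\{o\}}y\xi\|^2=\|P_{\{so\}}y\xi\|^2=\tfrac12\|y\|_2^2.
\end{equation}
Take $u\in A$ and expand it in $L^2$ as $u=\sum_{g\Lambda}v_gy_g$, with $y_g=E_{L\Lambda}(v_g^*u)$. The vector $v_gy_g\xi$ is supported on the endpoints of the edge $g\Lambda$. If this edge is disjoint from the base edge, then $\|y_g\|_2^2=\langle v_gy_g\xi,u\xi\rangle=0$. Now suppose that it shares exactly one endpoint with the base edge, and let $w$ be its other endpoint. All other edges at $w$ have coefficient zero. So \eqref{eq5} gives $\frac12\|y_g\|_2^2=\|P_{\{w\}}u\xi\|^2=0$. Therefore $u\in L\Lambda$.
\end{proof}

\section{Amenable subalgebras as hyperfinite equivalence relations}

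Composing the two constructions of Section 1 removes the compact space from the picture.

\begin{proof}[Proof of Theorem \ref{thmD}]
Choose an amenable action of $\Gamma$ on a compact metrizable space $X$. Let $\mu$ be given by Proposition \ref{measure}, and let $\cS$ be obtained from $\mu$ by Proposition \ref{sampling}. Then $p(g)\ge\frac12\|\mu\wedge g\mu\|$, and $p(g)=1$ when $g\mu=\mu$. So (i) and (ii) follow from the corresponding parts of Proposition \ref{measure}. Part (iii) follows from Proposition \ref{measure}(iii) and Proposition \ref{sampling}(ii).
\end{proof}

In particular $\cS\subset\cR_\Lambda$ forces $A\subset Q\rtimes\Lambda$. Results of measured group theory can thus be transferred to arbitrary amenable subalgebras. We illustrate this with the following theorem.

\begin{thm}[\cite{Bo18}]\label{bowen}
In the orbit relation of a free pmp action of a hyperbolic group, every aperiodic hyperfinite subrelation is contained in a unique maximal hyperfinite subrelation.
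\end{thm}

The non-ergodic case follows from the ergodic one by disintegration. The theorem implies that these relations have the following property.
\begin{enumerate}
\item[(U)] Two hyperfinite subrelations with aperiodic intersection generate a hyperfinite relation.
\end{enumerate}
Property (U) passes from an aperiodic relation to its restrictions. Indeed, one can extend both subrelations by the same aperiodic hyperfinite relation on the complement.

\begin{proof}[Proof of Corollary \ref{corC}(3)]
Exactness is invariant under measure equivalence \cite{Oz07}, so $\Gamma$ is exact. It suffices to check condition (3) of Theorem \ref{thmB}.

Let $\Xi$ be an ergodic coupling of $\Gamma$ with a hyperbolic group $H$, on which $\Gamma\times H$ acts freely (see \cite{Fu11}). Replace $H$ by $H\times\Z/k$ and $\Xi$ by $\Xi\times\Z/k$, with $k$ large. By ergodicity, an element of the full pseudogroup of $\Gamma\times H$ then maps a fundamental domain for $H$ into a fundamental domain for $\Gamma$. So for every pmp action $\Gamma\acts Z$, the orbit relation of $\Gamma\acts(\Xi/H)\times Z$ is isomorphic to a restriction of that of the free action $H\acts(\Xi\times Z)/\Gamma$. By Theorem \ref{bowen}, it has property (U).

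Now let $\Gamma\acts(\Omega,\bP)$ be free and pmp, and let $\cS\subset\cR_\Gamma$ be hyperfinite with $\cS\cap\cR_\Lambda$ aperiodic. Take $g\in\Gamma$ such that $(g\omega,\omega)\in\cS$ with positive probability. We must show that $g\in\Lambda$.

Consider the diagonal action on $(\Xi/H)\times\Omega^{\N}$, and write $z_i\in\Omega$ for the $i$-th coordinate of a point $z$. Put
\[
\cS_i:=\{(hz,z): h\in\Gamma,\ (hz_i,z_i)\in\cS\}.
\]
Each $\cS_i$ is hyperfinite and has aperiodic intersection with the hyperfinite relation $\cR_\Lambda$. By (U) and induction, $\cR_\Lambda\vee\cS_1\vee\dots\vee\cS_n$ is hyperfinite for every $n$. So is the increasing union of these relations.

The events $\{(gz,z)\in\cS_i\}$ are independent and have the same positive probability. Hence this union contains $(gz,z)$ for almost every $z$. It therefore contains the orbit relation of the free pmp action of $\langle\Lambda,g\rangle$, and this group is amenable. By maximality of $\Lambda$, we conclude that $g\in\Lambda$.
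\end{proof}

\end{document}
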